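\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\B}{\mathcal{B}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\db}{\bar\partial}
\newcommand{\step}[1]{\medskip\noindent\emph{Step #1.}}
\title{Equilibrium states and limit theorems for birational surface maps}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We establish a spectral gap for birational surface maps of dynamical degree greater than one, under a Diophantine condition that holds for all maps defined over a number field and for generic Cremona maps. It follows that small H\"older potentials have a unique equilibrium state and an analytic pressure. These states, which include the Bedford--Diller measure, satisfy the large deviation theorem, the Berry--Esseen theorem and the almost sure invariance principle.
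\end{abstract}

\section{Introduction}
Let $f$ be a birational self-map of a smooth complex projective surface $X$, with dynamical degree $\lambda>1$. Denote by $I^\pm$ the indeterminacy set of $f^{\pm1}$. After finitely many blow-ups \cite{DF}, the map is algebraically stable: the sets $f^i(I^-)$ and $f^{-j}(I^+)$ are finite and disjoint for all $i,j\geq0$. We always assume this. Under the condition
\begin{equation}\label{BD}
\sum_{n\geq0}\lambda^{-n}\log\dist(f^n(I^-),I^+)>-\infty,
\end{equation}
Bedford and Diller \cite{BD} intersected the Green currents and obtained a mixing invariant probability measure $\mu$. Its entropy is $\log\lambda$ by Dujardin \cite{Du}. Jonsson and Reschke \cite{JR} proved that (\ref{BD}) holds for maps defined over a number field.

We use a variant of (\ref{BD}) in which both orbits move. Put
$$\delta_n:=\min_{0\leq i,j\leq n}\dist(f^i(I^-),f^{-j}(I^+)),$$
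with $\delta_n=1$ for an automorphism. We say that $f$ is \emph{Diophantine} if
\begin{equation}\label{D}
\sum_{n\geq0}\kappa^{-n}\log\delta_n>-\infty\qquad\text{for every }\kappa>\lambda .
\end{equation}
This implies (\ref{BD}), and it holds in the two standard situations where (\ref{BD}) is known.

\begin{proposition}\label{examples}
If $X$ and $f$ are defined over a number field, then $f$ is Diophantine. If $f$ is any birational map of $\PP^2$ of degree $d\geq2$, then $A\circ f$ is algebraically stable and Diophantine for all $A$ outside a pluripolar subset of $\mathrm{GL}_3(\mathbb C)$.
\end{proposition}

On $\PP^2$, the measure $\mu$ is exponentially mixing by Vigny \cite{Vi}. De Th\'elin and Vigny \cite{DV} proved exponential mixing of all orders and the central limit theorem, as Bianchi and Dinh had done for H\'enon maps \cite{BiD1}. The finer limit theorems and the thermodynamic formalism, available for endomorphisms of $\PP^k$ \cite{BiD2}, have to our knowledge remained open for birational maps whose indeterminacy points may lie on the support of $\mu$. They are the subject of this article.

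An \emph{invariant measure} is a probability measure $\nu$ with $\nu(I^+)=0$ and $f_*\nu=\nu$. The \emph{pressure} of a continuous function $\varphi$ is
$$P(\varphi):=\sup_\nu\big(h_\nu+\nu(\varphi)\big),$$
where $h_\nu$ is the entropy. An \emph{equilibrium state} is an invariant measure attaining the supremum. We write $S_n\varphi:=\sum_{j<n}\varphi\circ f^j$.

\begin{theorem}\label{thermo}
Let $f$ be Diophantine and $0<\alpha\leq1$. There is a ball $\U$ centered at $0$ in $C^\alpha(X,\mathbb R)$ on which $P$ is real analytic and such that every $\varphi\in\U$ has a unique equilibrium state $\mu_\varphi$. We have $\mu_0=\mu$. Moreover, there is $C$ such that, for all $\varphi\in\U$, all $\psi,\psi'\in C^\alpha$ and every invariant measure $\nu$,
\begin{gather}
|\nu(\psi)-\mu_\varphi(\psi)|\leq C\|\psi\|_{C^\alpha}\sqrt{P(\varphi)-h_\nu-\nu(\varphi)},\label{effective}\\
|\mu_\varphi(\psi\cdot\psi'\circ f^n)-\mu_\varphi(\psi)\mu_\varphi(\psi')|\leq C\|\psi\|_{C^\alpha}\|\psi'\|_{C^\alpha}\lambda^{-\alpha n/12}.\label{mixing}
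\end{gather}
\end{theorem}

\begin{theorem}\label{limits}
Let $\varphi\in\U$, and let $\psi\in C^\alpha(X,\mathbb R)$ satisfy $\mu_\varphi(\psi)=0$. The limit $\sigma^2:=\lim n^{-1}\mu_\varphi((S_n\psi)^2)$ exists, and it vanishes if and only if $\psi$ is a coboundary in $L^2(\mu_\varphi)$. If $\sigma>0$, the following hold.
\begin{enumerate}
\item \emph{Large deviations.} There is a real analytic function $J(a)=a^2/(2\sigma^2)+O(a^3)$ such that $n^{-1}\log\mu_\varphi(S_n\psi>na)\to-J(a)$ for small $a>0$.
\item \emph{Berry--Esseen.} The distribution function of $S_n\psi/(\sigma\sqrt n)$ is uniformly within $O(n^{-1/2})$ of the standard Gaussian one.
\item \emph{Almost sure invariance principle.} For every $\varepsilon>0$, the process $(S_n\psi)$ can be coupled with a Brownian motion $\mathbf B$ so that $S_n\psi=\sigma\mathbf B(n)+o(n^{1/4+\varepsilon})$ almost surely.
\end{enumerate}
\end{theorem}

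These statements compare with earlier ones as follows.
\begin{itemize}
\item Theorem \ref{limits} appears to be new already for $\varphi=0$, where it sharpens the central limit theorem of \cite{DV} for Diophantine surface maps.
\item Luo and Zhou \cite{LZ} recently proved uniqueness of the measure of maximal entropy among measures that integrate the logarithm of the distance to the singular set. Inequality (\ref{effective}), of the type found by Kadyrov \cite{Kad} for subshifts, requires no integrability, is quantitative, and allows a potential.
\end{itemize}
We do not treat large potentials, the local limit theorem, or maps that satisfy (\ref{BD}) but not (\ref{D}).

\medskip
Let us describe the method. In \cite{Vi}, the diagonal is split into a cohomological term and an exact term, and the latter is controlled by Stokes' formula and the Cauchy--Schwarz inequality. Each such splitting costs regularity, whereas the study of $\mu(e^{zS_n\psi})$ requires one at every step of the orbit. Symbolic dynamics gives limit theorems for strongly positively recurrent diffeomorphisms \cite{BCS}, but that theory uses bounds on the derivative which fail here.

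We perform the splitting by Hodge theory, for the K\"ahler metrics
$$\Omega_W=\sum_{j\in W}\Lambda^{-|j|}(f^j)^*\omega$$
on the graphs of the iterates, with $\Lambda$ slightly larger than $\lambda$. For these metrics, $f$ is $\sqrt\Lambda$-bi-Lipschitz, even at its indeterminacy points. Hence $\lambda^{-1}f^*$ contracts $1$-forms and $3$-forms. We measure exact $2$-forms in $H^{-s}$ and coexact ones in $H^s$. Both are then contracted, only the action on cohomology remains, and H\"older functions still act by multiplication. Geometrically weighted sums of iterates also define the dynamical norms of \cite{BiD2}, and the principle that the large spectrum comes from cohomology is known for pseudo-Anosov maps \cite{FGL}.

The main difficulty is that the topology of the graphs and the potentials of $\Omega_W$ are unbounded, while we need a uniform gap for the Hodge Laplacian. We prove it in Section \ref{poincare}; this is where (\ref{D}) enters. Section \ref{gap} contains the spectral gap, and the two theorems are proved in Sections \ref{states} and \ref{last}.

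\section{Settings}\label{settings}
We fix a K\"ahler form $\omega$ for which $X$ has diameter at most $1$, and we normalize $dd^c=i\partial\db$. The letters $C$ and $c$ denote large and small positive constants. For automorphisms, the assertions concerning $I^\pm$ are empty.

The first lemma halves the exponent in (\ref{D}).

\begin{lemma}\label{orbit}
Let $f$ be Diophantine and $\kappa>\lambda$. There is $C$ such that, with $r_n:=\exp(-C\kappa^{n/2})$ and $k+l\leq n$, the map $f^{\pm k}$ is holomorphic and $r_n^{-1}$-Lipschitz on the balls of radius $r_n$ centered on $f^{\pm l}(I^\mp)$. Moreover, (\ref{BD}) holds.
\end{lemma}
\noindent\emph{Proof.} Put $\varepsilon_k:=\max_\pm|\log\dist(f^{\pm k}(I^\mp),I^\pm)|$. By \cite[Proposition 1.1]{BD},
$$\dist(f(x),f(y))\leq C\dist(\{x,y\},I^+)^{-C}\dist(x,y),$$
and likewise for $f^{-1}$. So for some $A$, with $K_k:=e^{A(1+\varepsilon_k)}$, the map $f^{\pm1}$ is holomorphic and $K_k$-Lipschitz on the balls of radius $1/K_k$ centered on $f^{\pm k}(I^\mp)$. By composition, the first assertion holds with $e^{-M_n}$ in place of $r_n$, where $M_n:=A\sum_{k<n}(1+\varepsilon_k)$.

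Condition (\ref{D}) gives $\varepsilon_k\leq|\log\delta_k|\leq C\kappa^k$, hence $M_n\leq C\kappa^n$. Let $j:=\lceil n/2\rceil$. If a point of $f^n(I^-)$ is at distance $r<e^{-M_j}$ from $I^+$, then $f^{-j}$ sends it to a point of $f^{n-j}(I^-)$ at distance at most $e^{M_j}r$ from $f^{-j}(I^+)$. The same holds for the inverse map, so
$$\varepsilon_n\leq M_j+|\log\delta_j|\leq C\kappa^{n/2}.$$
Thus $M_n\leq C\kappa^{n/2}$. Taking $\kappa<\lambda^2$ gives (\ref{BD}). \hfill$\Box$

\medskip
\noindent\emph{Proof of Proposition \ref{examples}.} In the arithmetic case, the orbits of $I^\pm$ lie in one number field. By Matsuzawa's bound \cite[Theorem 1.4]{Ma}, the $n$-th point of any well-defined orbit of $f^{\pm1}$ has Weil height $O(\kappa^n)$ for every $\kappa>\lambda$. Liouville's inequality for two distinct points gives $|\log\delta_n|=O(\kappa^n)$, hence (\ref{D}).

On $\PP^2$, let $F$ and $G$ be homogeneous lifts of $f$ and $f^{-1}$; both have degree $d$. For vectors $y^\pm$ representing points of $I^\pm$, define holomorphic functions of $A$ by
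$$P_0=Ay^-,\quad P_{i+1}=AF(P_i),\qquad Q_0=y^+,\quad Q_{j+1}=G(A^{-1}Q_j).$$
Locally uniformly in $A$, we have $\log\|P_i\|,\log\|Q_i\|\leq Cd^i$.

Choose generic coordinates, so that $a=[1:0:0]\notin I^+$ and $b=[0:0:1]\notin I^-$, the line $\{z_0=0\}$ avoids $I^-\cup\{f(a)\}$, and the line $\{z_2=0\}$ avoids $I^+\cup\{f^{-1}(b)\}$. Take $A_0=\mathrm{diag}(R,1,R^{-1})$ with $R$ large. For $A=A_0$, all the $[P_i]$ are close to $a$, all the $[A_0^{-1}Q_j]$ are close to $b$, and $[Q_j]$ is close to $I^+\cup\{f^{-1}(b)\}$. Therefore
$$\log\|P_i\wedge Q_j\|(A_0)\geq-Cd^n,\qquad n:=\max(i,j).$$
On a relatively compact domain of $\mathrm{GL}_3(\mathbb C)$ containing $A_0$, and for $C$ large, the series
$$\sum_{y^\pm,i,j}(n+1)^{-3}d^{-n}\big(\log\|P_i\wedge Q_j\|-Cd^n\big)$$
has negative terms and converges at $A_0$, so it is plurisubharmonic. Wherever it is finite, the orbits are well defined and disjoint, so that $\lambda=d$, and $|\log\delta_n|=O(n^3d^n)$. Countably many such domains cover the group. \hfill$\Box$

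\medskip
From now on, $f$ is Diophantine. For a finite interval $W\subset\mathbb Z$, let $X_W\subset X^W$ be the closure of the set of generic orbits $(f^j(x))_{j\in W}$. Its coordinates are denoted by $x_j$, and $\omega_j:=x_j^*\omega$. The map $f$ becomes the shift $X_{W+1}\to X_W$, which is an isomorphism, and $f^*\omega_j=\omega_{j+1}$. For $V\subset W$, we identify forms on $X_V$ with their pull-backs to $X_W$.

\emph{We may assume that all the $X_W$ are smooth.} Indeed, let $Y$ be the minimal resolution of the graph of $f$, with projections $\pi_0,\pi_1$. They are isomorphisms over $X\setminus I^+$ and $X\setminus I^-$ respectively. The lift $f_Y=\pi_0^{-1}\pi_1$ has indeterminacy set $\pi_1^{-1}(I^+)$, and its inverse has indeterminacy set $\pi_0^{-1}(I^-)$. Projecting their orbits by $\pi_0$ shows that $f_Y$ is stable and Diophantine. Since $\pi_0f_Y=\pi_1$, invariant measures of $f_Y$ give no mass to $\pi_0^{-1}(I^+)$, so they correspond bijectively to those of $f$.

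Now consider a sequence $(y_j)_{j\in W}$ with $\pi_1(y_j)=\pi_0(y_{j+1})$. Let $m$ be the last index with $\pi_0(y_m)\in I^+$, or $\min W$ if there is none. By stability, $\pi_0(y_j)\notin I^-$ for $j\leq m$ in the first case. So near this sequence, all coordinates are holomorphic functions of $y_m$. The space of such sequences is therefore smooth, and it equals $Y_W$. We replace $X$ by $Y$.

\medskip
We next recall the action on cohomology. On the union of the spaces $H^2(X_W,\mathbb C)$, use the norm given by
$$|\gamma|^2=2(\gamma\cdot\omega)^2/\omega^2-\gamma^2$$
on real $(1,1)$-classes, and by the $L^2$ norm on $H^{2,0}\oplus H^{0,2}$. The operator $f^*$ preserves the intersection form and is an isometry on the latter summand. By \cite[Theorem 3.5]{BFJ}, the Picard--Manin completion contains nef classes $\gamma^\pm$ with $f^*\gamma^\pm=\lambda^{\pm1}\gamma^\pm$, $\gamma^+\cdot\gamma^-=1$ and $\gamma^\pm\cdot\omega>0$. The intersection form is negative definite on their orthogonal complement among $(1,1)$-classes. Hence
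\begin{equation}\label{cohom}
\big|\lambda^{-n}(f^n)^*\gamma-(\gamma\cdot\gamma^-)\gamma^+\big|\leq C\lambda^{-n}|\gamma| .
\end{equation}
In particular, $\int\omega_i\wedge\omega_j\leq C\lambda^{|i-j|}$.

We fix
$$s:=\alpha/4,\qquad\Lambda:=\lambda^{1+s/8},\qquad\lambda<\kappa<\Lambda,\qquad q:=\kappa/\Lambda<1 .$$
For $W\ni0$, we endow $X_W$ with the K\"ahler form $\Omega_W:=\sum_{j\in W}\Lambda^{-|j|}\omega_j$. Then
\begin{equation}\label{metric}
\omega\leq\Omega_W,\qquad\int\Omega_W^2\leq C,\qquad\Lambda^{-1}\Omega_{W+1}\leq f^*\Omega_W\leq\Lambda\,\Omega_{W+1}.
\end{equation}
All constants below are independent of $W$.

For $N\geq1$, the current $\sum_{l=1}^N(f^l)^*\omega$ on $X$ has mass $O(\lambda^N)$. It is smooth outside $I(f^N)=\bigcup_{l<N}f^{-l}(I^+)$. By \cite[Proposition 1.3]{BD}, there is a quasi-plurisubharmonic function $v_N\leq0$, smooth outside $I(f^N)$ and comparable to $\log\dist(\cdot,I(f^N))$ near that set, such that
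\begin{equation}\label{potential}
B_N\,\omega+dd^cv_N\geq\sum_{l=1}^N(f^l)^*\omega,\qquad B_N=C_0\lambda^N .
\end{equation}
Here $C_0$ does not depend on $N$, and we choose it to work for $f^{-1}$ as well.

Our integrations by parts take the following form. Such energy estimates are standard in this subject, see \cite{BD,Vi}.

\begin{lemma}\label{stokes}
On $X_W$, let $h$ be a smooth real function and let $\eta,T$ be smooth semipositive $(1,1)$-forms with $dT=0$. Let $w$ be a continuous function on a neighborhood of the support of $h$, with values in $[-\infty,0]$. Assume that $w$ is smooth and $\eta+dd^cw\geq0$ wherever $w$ is finite. Then, for $t>0$,
$$\int_{\{w\geq-t\}}h^2(\eta+dd^cw)\wedge T\leq4\int h^2\eta\wedge T+4t\int dh\wedge d^ch\wedge T .$$
\end{lemma}
\noindent\emph{Proof.} Put $\zeta:=\max(0,1+w/2t)$. Stokes' formula and the Cauchy--Schwarz inequality give
$$\int h^2\zeta^2dd^cw\wedge T=-\int\zeta\,(2h\zeta\,dh+t^{-1}h^2dw)\wedge d^cw\wedge T\leq t\int dh\wedge d^ch\wedge T .$$
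Add $\int h^2\zeta^2\eta\wedge T$, and use that $\zeta\geq1/2$ on $\{w\geq-t\}$. \hfill$\Box$

\medskip
Finally, we need logarithmic cut-off functions. For $y\in X$ and $t$ larger than a constant $t_0$, there are smooth functions $\chi_{y,t}:X\to[0,1]$ and $w_{y,t}:X\to[-Ct,0]$ such that $\chi_{y,t}=1$ on $B(y,e^{-2t})$, $\chi_{y,t}=0$ outside $B(y,e^{-t})$, and
\begin{equation}\label{cutoff}
t\,d\chi_{y,t}\wedge d^c\chi_{y,t}\leq C\omega+dd^cw_{y,t}.
\end{equation}
To construct them, take a $C\omega$-plurisubharmonic function equal to $\log\dist(\cdot,y)+O(1)$ and smooth outside $y$. Compose it respectively with a step function and with a convex function, both smooth and rescaled by $t$.

\section{Uniform Poincar\'e inequalities}\label{poincare}
\begin{proposition}\label{hodge}
The positive eigenvalues of the Hodge Laplacian $\Delta$ of $(X_W,\Omega_W)$ on $2$-forms are bounded below by a positive constant independent of $W$. Moreover, for every smooth real function $h$ on $X_W$,
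\begin{equation}\label{functions}
\int h^2\Omega_W^2\leq C\int dh\wedge d^ch\wedge\Omega_W+C\int h^2\omega^2 .
\end{equation}
\end{proposition}
\noindent\emph{Proof.} The Hodge star exchanges exact and coexact $2$-forms, so a positive eigenvalue on $2$-forms is an eigenvalue on $1$-forms. By conjugation, it is one on $(0,1)$-forms. Applying $\db^*$ or $\db$ to an eigenform and conjugating again, it is an eigenvalue on functions or on $(2,0)$-forms. We treat functions in Steps 1 and 2, and $(2,0)$-forms in Steps 3 to 5.

Fix $N$ so large that $B:=B_N$ satisfies $32B\leq\Lambda^N$. Write $v:=v_N$ and $I:=I(f^N)$. For an interval $V$ of length at most $2N$, we give $X_V$ the metric $\sum_{i\in V}\omega_i$. Up to isometry, these are finitely many manifolds. If $\min V=m$, the function $v(x_m)$ is quasi-plurisubharmonic on $X_V$, so
\begin{equation}\label{skoda}
\mathrm{vol}_{X_V}\{v(x_m)<-t\}\leq Ce^{-ct}.
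\end{equation}

\step{1} Put $D:=\int dh\wedge d^ch\wedge\Omega_W$ and $E:=D+\int h^2\omega^2$. We claim that, for $j\in V\subset W$ with $V$ of length at most $2N$,
\begin{equation}\label{sobolev}
\|h\|_{L^4(X_V)}^2\leq C\Lambda^{|j|}E .
\end{equation}
Seen on $X_V$, the function $h$ is bounded and smooth outside a finite set, and its Dirichlet integral is at most $C\Lambda^{|j|}D$. Let $\bar h_j$ be its mean for $\omega_j^2$. The Poincar\'e--Sobolev inequality on $X_V$ gives $\|h-\bar h_j\|^2_{L^4(X_V)}\leq C\Lambda^{|j|}D$. Taking $V=\{j,j+1\}$, we get $|\bar h_{j+1}-\bar h_j|^2\leq C\Lambda^{|j|}D$. Summing a geometric series gives $\bar h_j^2\leq C\Lambda^{|j|}E$, hence (\ref{sobolev}).

\step{2} We prove (\ref{functions}). Its left-hand side is the finite sum $\Sigma$ of the numbers
$$b_{i,j}:=\Lambda^{-|i|-|j|}\int h^2\omega_i\wedge\omega_j,\qquad i,j\in W .$$
The terms with $|i|,|j|<N$ contribute at most $CE$, by (\ref{sobolev}). Consider a pair with $j\geq\max(N,|i|)$, and put $m:=j-N$. If $i>m$, then (\ref{sobolev}) gives $b_{i,j}\leq C\Lambda^{-j}E$.

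Suppose $i\leq m$. Put $w:=v(x_m)$ and $t:=K\kappa^j$, with $K$ a large constant. By (\ref{potential}) and Lemma \ref{stokes},
$$\int_{\{w\geq-t\}}h^2\omega_j\wedge\omega_i\leq4B\int h^2\omega_m\wedge\omega_i+4t\Lambda^{|i|}D .$$
Let $r:=r_{2j+N}\geq\exp(-C\kappa^j)$. On $\{w<-t\}$, the point $x_m$ is within $r$ of $I$. As $m-i\leq2j$, Lemma \ref{orbit} gives $\omega_i\leq r^{-2}\omega_m$ there. By (\ref{skoda}) and (\ref{sobolev}) on $X_{[m,j]}$,
$$\int_{\{w<-t\}}h^2\omega_j\wedge\omega_i\leq Cr^{-2}e^{-ct}\Lambda^jE\leq CE .$$
Therefore
$$b_{i,j}\leq4B\Lambda^{-N}b_{i,j-N}+Cq^jE .$$
The pairs with $j\geq\max(N,|i|)$ thus contribute at most $\Sigma/8+CE$. The three other families of pairs are obtained by exchanging $i$ with $j$, and $f$ with $f^{-1}$. So $\Sigma\leq\Sigma/2+CE$, which is (\ref{functions}).

Apply (\ref{functions}) to $h-\bar h_0$ and use the Poincar\'e inequality on $X$. This gives the uniform gap on functions.

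\step{3} The $L^2$ norm of a $(2,0)$-form does not depend on the metric. That of a $(2,1)$-form decreases when the metric increases, and $\|\beta\|^2_{k\Theta}=k^{-1}\|\beta\|_\Theta^2$. We need a known variant of H\"ormander's estimate, with an error term, due to Demailly.

Let $\Theta$ and $\Theta'=\Theta+dd^cg$ be K\"ahler forms on a compact surface, let $k>0$, and let $\beta$ be a smooth $\db$-closed $(2,1)$-form. Then there are smooth forms $u_1,\beta_1$ with
\begin{equation}\label{hormander}
\beta=\db u_1+\beta_1,\qquad k\|u_1\|^2+\|\beta_1\|_\Theta^2\leq e^{k\osc g}\|\beta\|^2_{\Theta'}.
\end{equation}
By scaling, we may take $k=1$. Let $\Box$ be the $\db$-Laplacian for $\Theta$ and the weight $e^{-g}$. Put $\beta_1:=(1+\Box)^{-1}\beta$, which is $\db$-closed, and $u_1:=\db^*\beta_1$. With weighted norms,
$$Q:=\|u_1\|^2+\|\beta_1\|^2=\langle\beta,\beta_1\rangle .$$
Let $e_1,e_2$ be the eigenvalues of $\Theta'$ with respect to $\Theta$, and write $(2,1)$-forms in a diagonalizing frame. The Bochner--Kodaira--Nakano inequality \cite[Chapter VII]{De} gives $Q\geq\int\sum_je_j|\beta_{1,j}|^2e^{-g}\,dV_\Theta$. By Cauchy--Schwarz,
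$$Q\leq\int\sum_je_j^{-1}|\beta_j|^2e^{-g}\,dV_\Theta=\int|\beta|^2_{\Theta'}e^{-g}\,dV_{\Theta'}.$$
Removing the weight gives (\ref{hormander}).

\step{4} We now move a $(2,0)$-form to a shorter interval. For $W=[a,b]\ni0$, put
$$c_j:=\Lambda^{-N\lceil|j|/N\rceil},\qquad\Theta_W:=c_a\omega_a+c_b\omega_b+\sum_{j\in W}c_j\omega_j .$$
This metric is uniformly equivalent to $\Omega_W$. Fix a parameter $R\geq1$; the constants will not depend on it. For a smooth $(2,0)$-form $u$ on $X_W$, put
$$\N_W(u):=\|\db u\|_{\Theta_W}+e^{-R}\|u\| .$$
Assume $b\geq|a|$ and $b>0$. Let $m$ be the largest multiple of $N$ that is less than $b$, and let $W':=[a,m]$. We claim that there is a smooth $(2,0)$-form $u'$ on $X_{W'}$ with
\begin{equation}\label{descent}
\|u-u'\|\leq C\sqrt R\,q^{m/4}\N_W(u),\qquad\N_{W'}(u')\leq(1+Cq^{m/4})\N_W(u).
\end{equation}

Put $w:=v(x_m)$, $\varepsilon:=\Lambda^{-m-N}$, $r:=r_{2m+2N}$ and $t:=K(\kappa^m+R)$, with $K$ a large constant. We first show that $u$ is negligible on $\{w<-t\}$. We have $m-a\leq2m+N$. So by Lemma \ref{orbit}, over $\{\dist(x_m,I)<r\}$ the projection $X_W\to X_{[m,b]}$ is an isomorphism, and $\Theta_W$ is at most $Cr^{-2}$ times the metric of $X_{[m,b]}$.

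Multiply $u$ by a cut-off function supported in this set, equal to $1$ where $\dist(x_m,I)<r/2$, and with gradient $O(1/r)$. By the elliptic estimate for $\db$ and the Sobolev inequality on $X_{[m,b]}$, the product has $L^4$ norm at most $Cr^{-1}(\|u\|+\|\db u\|_{\Theta_W})$. Together with (\ref{skoda}), this gives, for $K$ large,
\begin{equation}\label{negligible}
\|u\|_{L^2(w<-t)}\leq Cr^{-1}e^{-ct}\big(\|u\|+\|\db u\|_{\Theta_W}\big)\leq\sqrt\varepsilon\,q^m\N_W(u).
\end{equation}

Choose a smooth convex function $\rho$ that is constant on $(-\infty,-3t]$, with $1\leq\rho'\leq2$ on $[-2t,0]$ and $\rho''\geq1/(2t)$ on $[-2t,-t]$. The function $g:=2\varepsilon\rho(w)$ is smooth on $X_{W'}$, and $\osc g\leq12\varepsilon t\leq CRq^m$. Put $\Theta':=\Theta_{W'}+dd^cg$. Since $4\varepsilon B\leq c_m$, inequality (\ref{potential}) gives
$$\Theta'\geq(\Theta_{W'}-c_m\omega_m)+2\varepsilon\rho'(w)\sum_{j=m+1}^b\omega_j+2\varepsilon\rho''(w)\,dw\wedge d^cw .$$
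So $\Theta'$ is K\"ahler on $X_{W'}$. On $\{w\geq-2t\}$, where $X_W$ and $X_{W'}$ coincide, we have $\Theta'\geq\Theta_W$. On $\{-2t\leq w\leq-t\}$, we also have $\Theta'\geq\varepsilon t^{-1}dw\wedge d^cw$.

Let $\chi$ be a smooth function of $w$ with values in $[0,1]$, equal to $0$ for $w\leq-2t$ and to $1$ for $w\geq-t$, with derivative at most $2/t$. Then $\chi u$ is smooth on $X_{W'}$, and $|\db\chi|_{\Theta'}\leq C\varepsilon^{-1/2}$. By (\ref{negligible}),
$$\|u-\chi u\|\leq q^m\N_W(u),\qquad\|\db(\chi u)\|_{\Theta'}\leq\|\db u\|_{\Theta_W}+Cq^m\N_W(u).$$
Apply (\ref{hormander}) with $\Theta=\Theta_{W'}$, $\beta=\db(\chi u)$ and $k=q^{-m/2}/R$, and put $u':=\chi u-u_1$. We obtain
$$\|u_1\|\leq C\sqrt R\,q^{m/4}\N_W(u),\qquad\|\db u'\|_{\Theta_{W'}}\leq e^{Cq^{m/2}}\|\db(\chi u)\|_{\Theta'}.$$
As $\sqrt R\,e^{-R}\leq1$, this proves (\ref{descent}).

\step{5} Iterate Step 4, or its analogue for $f^{-1}$, always shortening the longer side of the interval, until it is $\{0\}$. Each value of $m$ occurs at most twice. We get a smooth form $u_0$ on $X$ with
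$$\|u-u_0\|\leq C\sqrt R\,\N_W(u),\qquad\|\db u_0\|_\omega\leq C\N_W(u).$$
By Hodge theory on $X$, the form $u_0$ is within $C\N_W(u)$ of a holomorphic form. If $u$ is orthogonal to the holomorphic $2$-forms, it follows that
$$\|u\|\leq C\sqrt R\,\big(\|\db u\|_{\Theta_W}+e^{-R}\|u\|\big).$$
For $R$ large, the last term is absorbed on the left. This is the uniform gap on $(2,0)$-forms. \hfill$\Box$

\section{Spectral gap}\label{gap}
Write $\|\cdot\|$ for the $L^2$ norm of $\Omega_W$. Decompose a smooth complex $2$-form on $X_W$ into its harmonic, exact and coexact parts, $u=u^h+u^e+u^c$, and define
$$\|u\|_W^2:=\|u^h\|^2+\|\Delta^{-s/2}u^e\|^2+\|\Delta^{s/2}u^c\|^2 .$$
By Proposition \ref{hodge}, replacing $\Delta$ with $1+\Delta$ changes this norm by a bounded factor. We have
\begin{equation}\label{basic}
\|u\|_W\leq C\|u\|^{1-s}(\|u\|+\|du\|)^s,\qquad\Big|\int u\wedge u'\Big|\leq\|u\|_W\|u'\|_W .
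\end{equation}
The first inequality follows from $\|\Delta^{1/2}u^c\|=\|du\|$. The second holds because the Hodge star commutes with $\Delta$ and exchanges exact and coexact forms.

Let $\mathcal E$ be the union of the spaces of smooth $2$-forms on the $X_W$. For $u\in\mathcal E$, put
$$\|u\|_\B:=\limsup_{W\nearrow\mathbb Z}\|u\|_W,$$
where the limit is over all intervals, ordered by inclusion. A smooth form on $X_V$ is pointwise bounded for $\Omega_W$, uniformly in $W\supset V$. So $\|\cdot\|_\B$ is finite by (\ref{metric}) and (\ref{basic}), and it is a norm by (\ref{basic}). Let $\B$ be the completion. The pairing $\int u\wedge u'$ extends continuously to $\B\times\B$. Put $L:=\lambda^{-1}f^*$.

\begin{proposition}\label{spectral}
The operator $L$ is bounded on $\B$, and so is multiplication by any smooth function on some $X_W$. Multiplication extends to a continuous action of the algebra $C^\alpha(X)$. There are $\T\in\B$ and $\ell\in\B^*$ with $\ell(\T)=\int\T\wedge\omega=1$ and $\ell(\omega)>0$, such that
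$$\|L^nu-\ell(u)\T\|_\B\leq C\lambda^{-3sn/8}\|u\|_\B .$$
\end{proposition}
\noindent\emph{Proof.}

\step{1} We begin with multiplication by a smooth function $g$. Consider three Hilbert norms, all diagonal in an eigenbasis of $\Delta$: the $L^2$ norm, the norm $(\|u\|^2+\|du\|^2)^{1/2}$, and the dual of the latter for the pairing $\int u\wedge u'$. On the harmonic, exact and coexact parts, their weights are
$$(1,1,1),\qquad(1,1,(1+\Delta)^{1/2}),\qquad(1,(1+\Delta)^{-1/2},1).$$
Multiplication by $g$ has norm at most $\|g\|_\infty$ for the first. It has norm at most $C(\|g\|_\infty+\|dg\|_\infty)$ for the second and, by duality, for the third. Interpolation of weighted $\ell^2$ spaces, with exponents $(1-2s,s,s)$, gives
$$\|gu\|_W\leq C\|g\|_\infty^{1-2s}(\|g\|_\infty+\|dg\|_\infty)^{2s}\|u\|_W .$$
So $g$ acts on $\B$.

Fix $\alpha'$ with $2s<\alpha'<\alpha$. A smooth function on $X$ of $C^{\alpha'}$ norm $1$ is a sum of smooth functions $g_k$ with $\|g_k\|_\infty\leq C2^{-k\alpha'}$ and $\|g_k\|_{C^1}\leq C2^{k(1-\alpha')}$. As $\Omega_W\geq\omega$, its operator norm is at most $C\sum2^{-k(\alpha'-2s)}$. Functions in $C^\alpha$ are $C^{\alpha'}$-limits of smooth functions, so the action extends to them.

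\step{2} Let $e_1,e_2\in[\Lambda^{-1},\Lambda]$ be the eigenvalues of $f^*\Omega_W$ with respect to $\Omega_{W+1}$. Changing from one metric to the other multiplies the $L^2$ density of a basic form by $e_i$ in degree $1$, by $1$ or $(e_1/e_2)^{\pm1}$ in degree $2$, and by $e_i^{-1}$ in degree $3$. Hence the $L^2$ operator norm of $L$ is at most $\Lambda/\lambda$ in degree $2$, and at most $\sqrt\Lambda/\lambda$ in degrees $1$ and $3$.

Now $\|\Delta^{-1/2}u^e\|$ is the least norm of a primitive of $u^e$, and $\|\Delta^{1/2}u^c\|=\|du\|$. Also, $L$ commutes with $d$. By interpolation,
\begin{equation}\label{contract}
\|Lu^e\|_{W+1}\leq\theta\|u^e\|_W,\qquad\|(Lu)^c\|_{W+1}\leq\theta\|u^c\|_W,
\end{equation}
where $\theta:=\Lambda^{1-s/2}/\lambda$ satisfies $\lambda^{-1}<\theta<\lambda^{-3s/8}$. The forms $u^h$ and $u^c$ have $L^2$ norm at most $C\|u\|_W$. So the harmonic and exact parts of their images are bounded too, and $L$ is bounded on $\B$.

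\step{3} We turn to the harmonic part. The harmonic representative of a real $(1,1)$-class $\gamma$ has squared norm $2(\gamma\cdot\Omega_W)^2/\Omega_W^2-\gamma^2$. By (\ref{metric}), the classes of $\Omega_W$ and $\omega$ are at bounded distance in the hyperbolic space of the intersection form. Thus the harmonic norm is uniformly equivalent to the norm $|\cdot|$ of (\ref{cohom}).

Take $u\in\mathcal E$ and $W$ large. Decompose $u_n:=L^nu$ on $X_{W+n}$, for $0\leq n\leq-\min W$. By (\ref{contract}), $\|u_n^c\|_{W+n}\leq\theta^n\|u\|_W$. The class $\gamma_n:=[u_{n+1}^h]-L[u_n^h]$ is that of the harmonic part of $Lu_n^c$, so $|\gamma_n|\leq C\theta^n\|u\|_W$. By (\ref{cohom}),
$$[u_n^h]=z_n\gamma^++O(\theta^n\|u\|_W),\qquad z_n:=\Big([u^h]+\sum_{k<n}\gamma_k\Big)\cdot\gamma^- .$$
The number $\ell_n(u):=\int u_n\wedge\omega$ does not depend on $W$, and
$$\ell_n(u)=z_n\,(\gamma^+\cdot\omega)+O(\theta^n\|u\|_W).$$
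Letting $W$ grow, we get $|\ell_{n+1}(u)-\ell_n(u)|\leq C\theta^n\|u\|_\B$. So $\ell_n$ converges to some $\ell\in\B^*$, with $\ell\circ L=\ell$ and $\ell(\omega)=(\omega\cdot\gamma^-)(\gamma^+\cdot\omega)>0$.

\step{4} Suppose that $\ell(u)=0$, and put $M:=\|u\|_W+\|u\|_\B$. Step 3 gives $|z_n|\leq C\theta^nM$, hence $\|u_n^h\|\leq C\theta^nM$. Since
$$u_{n+1}^e=Lu_n^e+(Lu_n^h+Lu_n^c)^e,$$
we deduce from (\ref{contract}) that $\|u_n^e\|_{W+n}\leq C(n+1)\theta^nM$. Therefore
$$\|L^nu\|_\B\leq C(n+1)\theta^n\|u\|_\B .$$
Applied to $u=L\omega-\omega$, this shows that $L^n\omega/\ell(\omega)$ converges to some $\T$. Applied to $u-\ell(u)\omega/\ell(\omega)$, it gives the proposition. \hfill$\Box$

\medskip
For $\varphi\in C^\alpha(X,\mathbb C)$, put $L_\varphi u:=e^\varphi Lu$, so that $L_\varphi^nu=e^{S_n\varphi}L^nu$. By analytic perturbation of a simple isolated eigenvalue \cite[Chapter VII]{Kato}, there are $p(\varphi)\in\mathbb C$, $\T_\varphi\in\B$ and $\ell_\varphi\in\B^*$, holomorphic in $\varphi$ near $0$, with $p(0)=0$, $\ell_\varphi(\T_\varphi)=1$ and
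\begin{equation}\label{perturbed}
\|e^{-np(\varphi)}L_\varphi^nu-\ell_\varphi(u)\T_\varphi\|_\B\leq C\vartheta^n\|u\|_\B,\qquad\vartheta:=\lambda^{-s/3}.
\end{equation}
For small $\varphi$, the numbers $\ell_\varphi(\omega)$ and $\int\T_\varphi\wedge\omega$ stay away from $0$.

Let now $\varphi$ be real and small. Then $p:=p(\varphi)$ is real, and
\begin{equation}\label{Z}
Z_n:=\int e^{S_n\varphi}\omega_0\wedge\omega_n=\lambda^n\int L_\varphi^n\omega\wedge\omega\asymp(\lambda e^p)^n .
\end{equation}
For $a,b\geq0$, consider the probability measures
$$\nu_{a,b}:=Z_{a+b}^{-1}\exp\Big(\sum_{j=-a}^{b-1}\varphi(x_j)\Big)\,\omega_{-a}\wedge\omega_b .$$
They are absolutely continuous, so they make sense on every $X_W$. For $g$ smooth on $X_W$, (\ref{perturbed}) gives
\begin{equation}\label{measure}
\nu_{a,b}(g)=\frac{\int L_\varphi^a(gL_\varphi^b\omega)\wedge\omega}{\int L_\varphi^{a+b}\omega\wedge\omega}\longrightarrow\ell_\varphi(g\T_\varphi)\qquad(a,b\to\infty).
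\end{equation}
The limit defines a probability measure $\hat\mu_\varphi$ on the compact space $\hat X:=\varprojlim X_W$. It is shift-invariant, since $\nu_{a,b}(g\circ f)=\nu_{a+1,b-1}(g)$. Let $\mu_\varphi$ be its image by $x_0$.

For $\varphi=0$, the same computation shows that, for any K\"ahler form $\beta$ on the original surface, $\lambda^{-a-b}(f^b)^*\beta\wedge(f^a)_*\beta$ converges to a multiple of $\mu_0$. By \cite[formula (6)]{BD}, it converges to a positive multiple of $\mu$. So $\mu_0=\mu$.

The next estimate controls visits to the indeterminacy set.

\begin{lemma}\label{tail}
If $\varphi$ is small enough, then for all $y\in X$, $t\geq1$ and $a,b\geq0$,
$$\nu_{a,b}\{x_0\in B(y,e^{-t})\}\leq Ct^{-c}.$$
\end{lemma}
\noindent\emph{Proof.} It suffices to bound $\nu_{a,b}(\chi)$ for $\chi:=\chi_{y,t}$ and $t$ large. By (\ref{cutoff}) and (\ref{functions}),
\begin{equation}\label{smallenergy}
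\int d\chi\wedge d^c\chi\wedge\Omega_W\leq C/t,\qquad\int\chi\,\Omega_W^2\leq C/\sqrt t .
\end{equation}
Let $L'_\varphi u:=\lambda^{-1}(f^{-1})^*(e^\varphi u)$ be the transpose of $L_\varphi$. Put
$$u_b:=e^{-bp}L_\varphi^b\omega,\qquad u'_a:=e^{-ap}(L'_\varphi)^a\omega,\qquad m_{a,b}:=\int\chi u_b\wedge u'_a .$$
By (\ref{Z}), $\nu_{a,b}(\chi)\leq Cm_{a,b}$.

Put $K:=\lambda^{s/4}$, so that $\Lambda/\lambda<K<\vartheta^{-1}$. For small $\varphi$, the number $K_1:=(\Lambda/\lambda)e^{\|\varphi\|_\infty+|p|}$ stays below a constant less than $K$. For $W$ large, we have pointwise $0\leq u_b\leq K_1^b\Omega_W$ and $0\leq u'_a\leq K_1^a\Omega_W$. We claim that
\begin{equation}\label{localized}
\|\chi u_b\|_\B\leq CK^b,\qquad\|\chi u'_a\|_\B\leq CK^a .
\end{equation}

Choose smooth approximations $\varphi_k$ of $\varphi$ with $\|\varphi_k\|_\infty\leq\|\varphi\|_\infty$, $\|\varphi_k-\varphi\|_\infty\leq C2^{-k\alpha}$ and $\|\varphi_k\|_{C^1}\leq C2^k$. Let $u_{b,k}:=e^{-bp}L_{\varphi_k}^b\omega$. Then
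$$du_{b,k}=e^{\varphi_k-p}\big(L\,du_{b-1,k}+d\varphi_k\wedge Lu_{b-1,k}\big).$$
The bound for $L$ on $3$-forms gives $\|du_{b,k}\|\leq Cb2^kK_1^b$. With (\ref{smallenergy}) and the pointwise bound, we obtain
$$\|d(\chi u_{b,k})\|\leq C(b+1)2^kK_1^b,\qquad\|\chi(u_{b,k+1}-u_{b,k})\|\leq Cb2^{-k\alpha}K_1^b .$$
Apply (\ref{basic}) and sum over $k$, which is possible since $\alpha(1-s)>s$. This gives the first half of (\ref{localized}). The second half is proved in the same way.

By (\ref{perturbed}) and (\ref{localized}), if $b\geq a$ then
$$|m_{a,b}-m_{a,b-1}|\leq C\vartheta^bK^a\leq C(\vartheta K)^b .$$
By transposition, $|m_{a,b}-m_{a-1,b}|\leq C(\vartheta K)^a$ if $a\geq b$. Given $n$, decrease the larger index until both are at most $n$, and then use the pointwise bounds and (\ref{smallenergy}). We get
$$m_{a,b}\leq C(\vartheta K)^n+CK^{2n}t^{-1/2}.$$
Taking $n=\lfloor c\log t\rfloor$ with $c$ small concludes the proof. \hfill$\Box$

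\medskip
In particular, $\mu_\varphi$ has no atom. So $\hat\mu_\varphi$ is carried by the orbits that avoid $I^+\cup I^-$. Hence $\mu_\varphi$ is an invariant measure, and $x_0$ is an isomorphism between the two systems. For $g_0,\dots,g_{n-1}\in C^\alpha(X)$, formula (\ref{measure}) and approximation by smooth functions give
\begin{equation}\label{words}
\mu_\varphi\Big(\prod_{j<n}g_j\circ f^j\Big)=e^{-np}\,\ell_\varphi\big(g_0L_\varphi\,g_1L_\varphi\cdots g_{n-1}L_\varphi\T_\varphi\big).
\end{equation}

\section{Equilibrium states}\label{states}
\begin{proposition}\label{variational}
For small real $\varphi\in C^\alpha$,
$$P(\varphi)=\log\lambda+p(\varphi)=h_{\mu_\varphi}+\mu_\varphi(\varphi).$$
\end{proposition}
\noindent\emph{Proof.}

\step{1} We prove $P(\varphi)\leq\log\lambda+p$ by a weighted form of Gromov's argument \cite{Gr}. The natural extension of an invariant measure lives on $\hat X$. By the variational principle \cite[Chapter 9]{Wa}, it suffices to bound the growth of $\sum_{x\in F}e^{S_n\varphi(x)}$, where $F\subset X_{[0,n]}$ is $\varepsilon$-separated for the distance $\max_j\dist(x_j,x_j')$.

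The balls of radius $\varepsilon/2$ centered on $F$ are disjoint. By Lelong's inequality in a product of charts, each has volume at least $c(\varepsilon)$ for the form $(\sum_j\omega_j)^2$, independently of $n$. On each ball, $S_n\varphi$ varies by at most $Cn\varepsilon^\alpha$. Hence
$$\sum_{x\in F}e^{S_n\varphi(x)}\leq C(\varepsilon)e^{Cn\varepsilon^\alpha}\sum_{0\leq i,j\leq n}\int e^{S_n\varphi}\omega_i\wedge\omega_j .$$
Each integral is at most $e^{(n-|i-j|)\|\varphi\|_\infty}Z_{|i-j|}$. This is at most $C(\lambda e^p)^n$, by (\ref{Z}) and because $e^{\|\varphi\|_\infty}\leq\lambda e^p$. Let $n\to\infty$ and then $\varepsilon\to0$.

\step{2} For the lower bound, we code orbits. Fix $k\geq1$ and a small neighborhood $U$ of $I(f^k)$. Take a finite partition $\mathcal P$ of $X$ with $\mu_\varphi$-negligible boundaries, having $U$ as one piece. We choose the other pieces so small that each lies in a ball $B(y,e^{-2t})$, $t\geq t_0$, with the following properties:
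\begin{itemize}
\item $f,\dots,f^k$ are holomorphic near $\overline B(y,e^{-t})$, and $S_k\varphi$ varies by at most $1$ on this ball;
\item $f^k$ maps this ball into an open set where $\omega$ has a potential with values in $[-1,0]$.
\end{itemize}

Let $n=km$ and $\nu_n:=\nu_{0,n}$. For $j<m$, let $\xi_j$ be the piece of $\mathcal P$ containing $x_{jk}$. For $jk\leq i<(j+1)k$, put $\tau_i:=0$ if $\xi_j\neq U$. Otherwise, let $\tau_i$ be the least integer $\tau\geq1$ with
$$\dist(x_i,I^+)\geq\exp(-t_02^\tau).$$
Lemma \ref{tail} gives $\nu_n(\tau_i>l)\leq C2^{-cl}$. It also shows that $\nu_n(\xi_j=U)$ is uniformly small when $U$ is small. Hence $\varepsilon_U:=\sup_{n,i}\nu_n(\tau_i)$ tends to $0$ as $U$ shrinks, and so does the supremum of the Shannon entropies $H(\tau_i)$.

\step{3} Let $A$ be a set on which all the $\xi_j$ and $\tau_i$ are constant. We claim that
\begin{equation}\label{cell}
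\int_A\omega_0\wedge\omega_n\leq\exp\Big(C(m+1)+C\sum_i\tau_i\Big),
\end{equation}
with $C$ independent of $k$ and $\mathcal P$. For a smooth real function $h$ on $X_{[0,n]}$, put
$$Q_i(h):=\int(dh\wedge d^ch+h^2\omega_i)\wedge\omega_0 .$$
By (\ref{cutoff}) and Lemma \ref{stokes}, multiplying $h$ by $\chi_{y,t}(x_i)$ or by $1-\chi_{y,t}(x_i)$ multiplies $Q_i(h)$ by at most a constant, independent of $y$ and $t$.

We start from $h=1$, for which $Q_0=\int\omega^2$. We move forward in time, keeping $h=1$ on $A$.

If $i=jk$ and $\xi_j\neq U$, multiply $h$ by the function $\chi_{y,t}(x_i)$ attached to the piece $\xi_j$. Near the new support, $\omega_{i+k}=dd^cw$ with $-1\leq w\leq0$. Lemma \ref{stokes}, with $\eta=0$, gives $Q_{i+k}\leq5Q_i$. So the whole block of length $k$ costs a constant factor.

If $\tau_i\geq1$, multiply $h$ by $\prod_{y\in I^+}(1-\chi_{y,t}(x_i))$, with $t=t_02^{\tau_i}$. On the new support, $v_1(x_i)\geq-Ct$. By (\ref{potential}) for $N=1$ and Lemma \ref{stokes}, $Q_{i+1}\leq C2^{\tau_i}Q_i$.

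At the end, $\int_A\omega_0\wedge\omega_n\leq Q_n(h)$, and (\ref{cell}) follows.

\step{4} On $A$, the sum $S_n\varphi$ varies by at most $m+2\|\varphi\|_\infty\sum\tau_i$. So for $x\in A$,
$$-\log\nu_n(A)\geq\log Z_n-S_n\varphi(x)-C(m+1)-C\sum_i\tau_i .$$
Integrate against $\nu_n$, and write $\xi=(\xi_0,\dots,\xi_{m-1})$:
$$H(\xi)+\sum_iH(\tau_i)\geq\log Z_n-\nu_n(S_n\varphi)-C(m+1)-Cn\varepsilon_U .$$
By (\ref{measure}), $n^{-1}\nu_n(S_n\varphi)\to\mu_\varphi(\varphi)$. Moreover, for fixed $l$, the law of $(\xi_j,\dots,\xi_{j+l-1})$ converges to the corresponding law for $\mu_\varphi$ as $j$ and $m-j$ tend to infinity. Subadditivity of entropy, as in Misiurewicz's proof of the variational principle, gives
$$\limsup_{m\to\infty}m^{-1}H(\xi)\leq h_{\mu_\varphi}(f^k,\mathcal P)\leq k\,h_{\mu_\varphi}.$$
Divide by $n$, let $m\to\infty$, and then shrink $U$. With (\ref{Z}), we obtain
$$h_{\mu_\varphi}\geq\log\lambda+p-\mu_\varphi(\varphi)-C/k .$$
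Letting $k\to\infty$ and comparing with Step 1 finishes the proof. \hfill$\Box$

\medskip
\noindent\emph{Proof of Theorem \ref{thermo}.} Choose the ball $\U$, of radius $r$, so that all the above holds on the complex ball of radius $3r$. By Proposition \ref{variational}, $P=\log\lambda+p$ is analytic and $\mu_\varphi$ is an equilibrium state. Estimate (\ref{mixing}) follows from (\ref{words}) and (\ref{perturbed}), since $\vartheta=\lambda^{-\alpha/12}$.

Differentiating the eigenvalue equation gives $Dp(\varphi)\psi=\ell_\varphi(\psi\T_\varphi)=\mu_\varphi(\psi)$. So for $\psi$ real with $\|\psi\|_{C^\alpha}=1$, for $|t|\leq r$ and for every invariant measure $\nu$,
$$h_\nu+\nu(\varphi)+t\nu(\psi)\leq P(\varphi+t\psi)\leq P(\varphi)+t\mu_\varphi(\psi)+Ct^2 .$$
We may assume $C\geq1/r$. Taking $t=(\nu(\psi)-\mu_\varphi(\psi))/2C$ gives (\ref{effective}), which implies uniqueness. \hfill$\Box$

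\section{Limit theorems}\label{last}
It remains to apply the spectral method of Nagaev and Guivarc'h, for which we refer to \cite{HH}.

\medskip
\noindent\emph{Proof of Theorem \ref{limits}.} Put $\Phi(z):=p(\varphi+z\psi)-p(\varphi)$ for small complex $z$. By (\ref{words}) and (\ref{perturbed}),
\begin{equation}\label{laplace}
\mu_\varphi(e^{zS_n\psi})=e^{-np(\varphi)}\ell_\varphi(L_{\varphi+z\psi}^n\T_\varphi)=e^{n\Phi(z)}G_n(z).
\end{equation}
Here the $G_n$ are holomorphic on a fixed disc, equal to $1$ at $0$, and converge uniformly to a function without zeros. We have $\Phi(0)=\Phi'(0)=0$. Differentiating twice gives
$$\mu_\varphi((S_n\psi)^2)=n\Phi''(0)+O(1).$$
Hence $\sigma^2=\Phi''(0)$. It vanishes exactly when $(S_n\psi)$ is bounded in $L^2(\mu_\varphi)$, that is, when $\psi$ is an $L^2$ coboundary.

Assume $\sigma>0$. Then $\Phi$ is strictly convex on a real interval around $0$. By (\ref{laplace}) and the local G\"artner--Ellis theorem \cite{HH}, the first assertion holds, with $J$ the Legendre transform of $\Phi$ on this interval.

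For $|t|\leq c\sqrt n$, formula (\ref{laplace}) and $G_n(z)=1+O(|z|)$ give
$$\Big|\mu_\varphi\big(e^{itS_n\psi/(\sigma\sqrt n)}\big)-e^{-t^2/2}\Big|\leq\frac C{\sqrt n}(|t|+|t|^3)e^{-t^2/4}.$$
Esseen's smoothing inequality yields the second assertion.

For the third, we use Gou\"ezel's theorem \cite[Theorem 2.1]{Go}. It gives the almost sure invariance principle, with any error exponent larger than $1/4$, for a bounded stationary process $(A_j)$ with the following property. There are operators $\mathcal L_t$ on a Banach space, a vector $u$ and a functional $\xi$ such that
$$\mathbb E\exp\Big(i\sum_{j<n}t_jA_j\Big)=\xi(\mathcal L_{t_{n-1}}\cdots\mathcal L_{t_0}u)$$
for small real $t_j$, the powers of $\mathcal L_0$ converge exponentially to a rank one projection, and the $\mathcal L_t$ are uniformly power bounded for small $t$.

Let $\mathcal L_t$ be the adjoint of $e^{-p(\varphi)}L_{\varphi+it\psi}$ on $\B^*$. Take $u=\ell_\varphi$, and let $\xi$ be evaluation at $\T_\varphi$. For $A_j=\psi\circ f^j$, the required identity is (\ref{words}). The two other conditions follow from (\ref{perturbed}), because $\operatorname{Re}\Phi(it)\leq0$ for small real $t$. \hfill$\Box$

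\end{document}
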